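# Intervals in pinned distance sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact set $E\subset\mathbb R^d$ with $\dim E>\frac{d^2+d-1}{2d-1}$ contains a point whose pinned distance set contains an interval. This improves the best known threshold in every dimension; in the plane it replaces $7/4$ by $5/3$. The result follows from an exceptional set estimate that holds for all distance functions with definite cinematic curvature. We also construct a set of dimension at least $\frac{d+1}2$ all of whose pinned distance sets have empty interior, so the threshold is not $d/2$.

## 1. Introduction

Let $d\ge2$, let $\mathcal U,\mathcal V\subset\mathbb R^d$ be open, and let $\Phi:\mathcal U\times\mathcal V\to\mathbb R$ be smooth. Throughout, $E\subset\mathcal U$ and $F\subset\mathcal V$ are nonempty compact sets, and $\dim$ is Hausdorff dimension. Put
$$\Delta^y(E)=\{\Phi(x,y):x\in E\},\qquad \operatorname{Exc}(E)=\{y\in\mathcal V:\Delta^y(E)\text{ has empty interior}\}.$$
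We always assume the Phong–Stein condition
$$\det\begin{pmatrix}0&\nabla_x\Phi\\ \nabla_y\Phi&\partial^2_{xy}\Phi\end{pmatrix}\ne0 .$$
Then $x\mapsto\nabla_y\Phi(x,y)$ immerses $\{x:\Phi(x,y)=t\}$ as a hypersurface $\Sigma_{y,t}$. We call $\Phi$ *cinematic* if the second fundamental forms of these hypersurfaces are nondegenerate (Sogge's condition), and *elliptic* if they are definite. In the plane the two notions coincide. The Euclidean distance is elliptic off the diagonal, and so is any Riemannian distance between nearby distinct points. Our proofs are local, so the singularity on the diagonal is harmless.

### Previous results

Iosevich and Liu [IL] proved the following for cinematic $\Phi$, with $b=\frac{d-1}{d+1}\dim F$. There is a probability measure on $F$ such that, for almost every $y$:

* (i) $\dim\Delta^y(E)\ge\beta$ if $\dim E+b>d-1+\beta$, where $0<\beta\le1$;
* (ii) $\Delta^y(E)$ has positive measure if $\dim E+b>d$;
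* (iii) $\Delta^y(E)$ has nonempty interior if $\dim E+b>d+1$.

Part (iii) says that $\dim\operatorname{Exc}(E)\le\frac{d+1}{d-1}(d+1-\dim E)$, which is vacuous in the plane. Peres and Schlag [PS] had obtained the bound $d+2-\dim E$; see [GPPP] for general $\Phi$.

For the Euclidean distance, the positive measure problem has since seen much progress [Liu, GIOW, DORZ]. A proof of the unpinned Falconer conjecture has been given by OpenAI [OAI]; see also [BIY]. These results do not produce intervals.

The best known conditions ensuring that the Euclidean $\Delta^y(E)$ contains an interval for some $y\in E$ are:

* $\dim E>7/4$ for $d=2$, and $\dim E>12/5$ for $d=3$, due to Borges, Foster, Ou and Palsson [BFOP];
* $\dim E>\frac{d^2+d}{2d-1}$ for $d\ge4$, due to Borges, Ou and Pasquariello [BOP].

For $d\ge4$, inserting the recent cone estimates of Du, Harris and Li [DHL] into the usual $L^2$ argument would give at best $\frac{d^2+d-1/2}{2d-1}$.

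### New results

**Theorem 1.** *If $\Phi$ is elliptic and $\dim E>\frac{d+1}2$, then*
$$\dim\operatorname{Exc}(E)\le1+\frac d{d-1}\,(d-\dim E).$$

For such $\Phi$ and $E$, conclusion (iii) therefore holds as soon as $\dim E+\frac{d-1}{d}(\dim F-1)>d$. Comparing the bound with $\dim E$ gives the following.

**Corollary 2.** *Let $E$ be a compact subset of $\mathbb R^d$, or of a smooth Riemannian $d$-manifold. If $\dim E>\frac{d^2+d-1}{2d-1}$, then $\Delta^y(E)$ contains an interval for some $y\in E$.*

It has been conjectured that $d/2$ is the correct threshold here; see [BP]. This is false.

**Theorem 3.** *Let $\Phi(x,y)=|x-y|$.*

*(a) There is a compact $E\subset\mathbb R^d$ with $\dim E\ge\frac{d+1}2$ such that $\Delta^y(E)$ has empty interior for every $y\in E$.*

*(b) For each $1<s<d$ there is a compact $E$ with $\dim E\ge s$ and $\dim\operatorname{Exc}(E)\ge d+1-s$.*

| $d$ | 2 | 3 | 4 | 5 |
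|---|---|---|---|---|
| Previous threshold | 7/4 | 12/5 | 20/7 | 10/3 |
| Corollary 2 | **5/3** | **11/5** | **19/7** | **29/9** |
| Lower bound, Theorem 3 | 3/2 | 2 | 5/2 | 3 |

We do not close the gap between the last two rows.

We also record a much simpler result that needs no ellipticity.

**Theorem 4.** *For every cinematic $\Phi$, statements (i)–(iii) hold with $b=\min\{\dim F,\frac{d-1}2\}$.*

This improves all three parts of [IL] whenever $0<\dim F<\frac{d+1}2$, which is where [IL] improves on [PS]. Its Euclidean case already follows from Liu's identity [Liu] and Mattila's spherical average bound [Mat]. For $\dim E>\frac{d+3}2$ it gives $\dim\operatorname{Exc}(E)\le d+1-\dim E$, and Theorem 3(b) shows that this is sharp.

### Method

Earlier proofs show that the pinned distance measure has a continuous density. We instead prove a lower bound for the incidences between $E$ and a family of spheres. This lets us delete from each sphere the caps along which too many other spheres are tangent to it. The main point, Proposition 9, is that the deleted caps have small Hausdorff content in a dimension below that of a typical slice of $E$.

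Several ingredients come from earlier work.

* Deleting heavy wave packets is the idea of [GIOW]. Smooth multiscale masks also appear in [OAI].
* Lemma 6 is a masked version of the weighted consequences of refined decoupling in [GIOW, CIW]. Coefficients are frozen as in [BHS, ILX].
* The high–low method is from [GSW], and [CPZ] uses it for incidence lower bounds.
* Decoupling is used to count tangencies in [MO].

The only deep result we use is the following.

**Decoupling theorem** [BD]. *Let $p=2(k+2)/k$, and let $\mathsf M$ lie in a compact set of definite $k\times k$ matrices. Let $T$ run over the grid cubes of side $K^{-1}$ in a bounded subset of $\mathbb R^k$. Suppose $G_T:\mathbb R^{k+1}\to\mathbb C$ has Fourier support within $O(K^{-2})$ of $\{(v,\frac12\mathsf Mv\cdot v):v\in3T\}$. Then*
$$\Big\|\sum_T G_T\Big\|_p^2\le C_\varepsilon K^\varepsilon\sum_T\|G_T\|_p^2 .$$

## 2. Set-up

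In Sections 2–6, $\Phi$ is elliptic. Put $k=d-1$ and $n=d+1$.

### Normal form

Fix $(x_*,y_*)$. Write $z=(y,t)\in\mathbb R^n$ and $z_*=(y_*,\Phi(x_*,y_*))$. We may assume $\partial_{x_d}\Phi\ne0$. With $x=(\theta,x_d)$, the level set $\{\Phi(\cdot,y)=t\}$ is then locally a graph $x_d=g(z,\theta)$. An unadorned $\nabla$ is the gradient in $\theta$. Put
$$\Pi_\theta(z)=(g(z,\theta),\nabla g(z,\theta)),\qquad P(\theta)=P_{z,z'}(\theta)=g(z,\theta)-g(z',\theta).$$

We have $\partial_zg=(\partial_{x_d}\Phi)^{-1}(-S(\theta),1)$, where $S=\nabla_y\Phi$ parametrizes $\Sigma_{y,t}$. Hence $\partial_z\Pi_\theta$ has rank $n-1$. Its kernel is spanned by $(N,N\cdot S)$, where $N$ is normal to $\Sigma_{y,t}$. The derivative of $\nabla^2g$ in this direction is a nonzero multiple of the second fundamental form, so it is definite. Rotate $z$ so that this direction at the base point is $e_n$, and put
$$\Psi_\theta(z)=(\Pi_\theta(z),z_n).$$

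Let $g_1$ be the first order Taylor polynomial of $g$ in $z$ at $z_*$. Replace $g$ by $g_1+\chi((z-z_*)/r)(g-g_1)$, where $\chi$ is a cutoff equal to $1$ near $0$. For $j\le2$, uniformly in $z,z'\in\mathbb R^n$,
$$\nabla^jP(\theta)=(z-z')\cdot\partial_z\nabla^jg(z_*,\theta_*)+o(1)|z-z'|\qquad(r\to0,\ \theta\to\theta_*).$$

Fix a small $r$, and dilate and translate first $\theta$ and then $z$. We use the sup norm for $z$. We may then assume that $\theta_*$ and $z_*$ are the centres of $\Omega=[0,1)^k$ and $Q_0=[0,1)^n$, that $g$ is unmodified on $Q_0$, and that the following hold for $\theta\in3\Omega$.

**(G1)** $\Psi_\theta$ is a diffeomorphism of $\mathbb R^n$. The functions $\partial_zg$ and $D\Psi_\theta^{-1}$ are bounded, with all their derivatives. Moreover $|P|,|\nabla P|,\|\nabla^2P\|\le|z-z'|$.

**(G2)** There is $c_0>0$ such that, if $|P(\theta)|+|\nabla P(\theta)|\le c_0|z-z'|$ for some $\theta$, then $\pm\nabla^2P\ge c_0|z-z'|$ on all of $3\Omega$, for one choice of sign.

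Define the *boxes*
$$B(z,\theta;\ell,w,h)=\{z':|z-z'|\le\ell,\ |\nabla P(\theta)|\le w,\ |P(\theta)|\le h\}.$$
By Taylor's theorem, if $|\theta-\theta'|\le\sigma$ then
$$B(z,\theta;\ell,w,h)\subset B(z,\theta';\ell,\ w+\ell\sigma,\ h+w\sigma+\ell\sigma^2).\tag{1}$$

The letters $I,J,L$ denote dyadic subcubes of $\Omega$. The cube $I$ has centre $\theta_I$ and side $\sigma_I$. We write $\Pi_I=\Pi_{\theta_I}$ and $\Psi_I=\Psi_{\theta_I}$.

### Standing assumptions

Fix $0<a\le k/2$ and put
$$\kappa=a/k,\qquad \alpha=1+a+\kappa,\qquad\tau=k-a .$$
Note that $a+2\kappa=an/k$. Fix a power of two $C_0\ge3d$.

Let $A\ge1$, let $\delta>0$ be small, and let $\nu$ be a probability measure on $Q_0$ such that, for all $z$ and $\theta$,
$$\nu\{z':|z-z'|\le r\}\le Ar^\alpha\qquad(r>0),\tag{2}$$
$$\nu\big(B(z,\theta;\ell,C_0w,C_0h)\big)\le A\,h\,w^a\ell^\kappa\qquad(\delta\le h\le w\le\ell\le1).\tag{3}$$

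Fix $0<\eta<1$, and let $\varepsilon$ be a sufficiently small multiple of $\eta$, depending on $d$. For a dyadic $h<1$, let $K=K(h)$ be the power of $4$ with $h^{-\varepsilon}\le K<4h^{-\varepsilon}$.

Implicit constants may depend on $g,a,A,\eta,\varepsilon$. They never depend on $\delta$, on the scales, or otherwise on $\nu$. We write $X\lessapprox Y$ if $X\lesssim K^CY$ with $C$ depending only on $d$; the same convention applies to $K^{O(1)}$. Such factors can be absorbed into $h^{-\eta/100}$.

An error is *negligible* if it carries a factor $h^{100n}$. A *high order mollifier* is a smooth $\phi$ supported in the unit ball with $\hat\phi(\xi)=1+O(|\xi|^N)$, where $N$ is large in terms of $\varepsilon$. We write $\phi_r$ for its $L^1$-normalized dilate.

## 3. Bad cubes and masks

A *shape* is a triple $\mathbf b=(\ell,w,h)$ of dyadic numbers with $h\le w\le\ell\le1$ such that either

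* $w^2=\ell h$ (a *plank shape*), or
* $\ell=1$ and $w^2\ge h$.

Its *length* is $\ell$, its *thickness* is $h$, and its *angle* is $h/w$. The angle is at most $\sqrt{h/\ell}$. Its *threshold* is
$$m(\mathbf b)=Ah^{1-\eta}w^a\ell^\kappa .$$
Let $I$ have side $h/w$, and put $B_{\mathbf b}(z,I)=\bigcup_{\theta\in\bar I}B(z,\theta;\ell,w,h)$. By (1),
$$B_{\mathbf b}(z,I)\subset B(z,\theta;\ell,C_0w,C_0h)\qquad\text{for every }\theta\in I.\tag{4}$$

We now make three definitions simultaneously, by induction on decreasing $h$.

**Masks.** For dyadic $h\le\ell\le1$ put
$$\varphi_{\ell,h}(z,\theta)=\prod_{\mathbf b'}e_{\mathbf b',I'}(z),\qquad \nu^{\ell,h}_\theta=\varphi_{\ell,h}(\cdot,\theta)\,\nu .$$
The product is over plank shapes $\mathbf b'=(\ell',w',h')$ with $\ell'\le\ell$ and $h'>h^{1-6\varepsilon}$. The cube $I'$ has side $h'/w'$ and contains $\theta$. The factors $e_{\mathbf b',I'}$ take values in $(0,1]$ and are defined below. Every factor has angle strictly greater than $\sqrt{h/\ell}$. Also
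$$\varphi_{\ell,h}\le\varphi_{\ell_1,h_1}\qquad\text{if }h\le h_1\le\ell_1\le\ell.\tag{5}$$

**Good points.** For a shape $\mathbf b=(\ell,w,h)$ and a cube $I$ of side $h/w$, let
$$G_{\mathbf b,I}=\{z:\nu^{\ell,h}_\theta(B_{\mathbf b}(z,I))\le m(\mathbf b)\}.$$
Here $\theta\in I$, and the measure does not depend on its choice.

**Factors.** Let $\mathbf b$ be a plank shape. In the coordinates $\Psi_I$, tile $\mathbb R^n$ by rectangles with sides $c(h,w,\dots,w,\ell)$. Choose $c$ so small that $z'\in B_{\mathbf b}(z,I)$ whenever $z,z'$ lie in the double of one rectangle. Take a standard smooth partition of unity subordinate to the doubles. Let $\zeta$ be the sum of those members whose supports miss $G_{\mathbf b,I}$, and set
$$e_{\mathbf b,I}=h^{n\zeta}.$$

Then $e_{\mathbf b,I}=1$ on $G_{\mathbf b,I}$. Each member not included in $\zeta$ has support of $\nu_\theta^{\ell,h}$-measure at most $m(\mathbf b)$. Off those supports, $e_{\mathbf b,I}=h^n\le m(\mathbf b)$. Hence
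$$e_{\mathbf b,I}\,\nu_\theta^{\ell,h}\ \text{ gives mass }\lesssim m(\mathbf b)\text{ to every rectangle of the tiling.}\tag{6}$$

This completes the induction. Call $I$ *bad for $z$* if $z\notin G_{\mathbf b,I}$ for some shape $\mathbf b$ of angle $\sigma_I$. Let $\mathcal Z(z)$ be the family of maximal bad cubes. By (3) and (4), only shapes of thickness less than $\delta$ produce bad cubes.

## 4. A weighted $L^2$ estimate

Fix dyadic $h\le\ell\le1$ with $h<1$, and fix $\xi\in\mathbb R^k$ with $|\xi|\le K(\ell h)^{-1/2}$. A *wave on $J$* is a function
$$u_J(z)=\iint e^{i(\lambda g(z,\theta)+\xi\cdot\nabla g(z,\theta))}f_J(\theta,\lambda)\,d\theta\,d\lambda,$$
where $f_J\in L^2$ is supported in $3J\times\{K^{-2}\le h|\lambda|\le K\}$.

**Lemma 5.** *Let $J$ have side $\sigma\le\sqrt{h/\ell}$. Let $\omega$ be a measure whose support has diameter $O(\ell)$. Suppose $(\Pi_J)_*\omega$ gives mass at most $M$ to each axis-parallel rectangle with sides $(h,h/\sigma,\dots,h/\sigma)$. Then*
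$$\int|u_J|^2d\omega\lessapprox Mh^{-1}\sigma^k\|f_J\|_2^2 .$$

*Proof.* Write $\Pi_J(z)=(q_0,q)$ and $v=\theta-\theta_J$. The phase equals
$$\lambda(q_0+v\cdot q)+\xi\cdot q+\mathcal R,$$
where the $z$-derivatives of $\mathcal R$ of positive order are $O(|\lambda|\sigma^2+|\xi|\sigma)=O(K/\ell)$.

Multiply $e^{i\mathcal R}$ by a cutoff to a cube of side $O(\ell)$ containing the support of $\omega$, and expand it in a Fourier series in $z$. The $j$-th coefficient is $O(K^{n+1}(1+|j|)^{-n-1})$, uniformly in $(\theta,\lambda)$. It therefore suffices to treat
$$G(q_0,q)=\iint e^{i\lambda(q_0+v\cdot q)}f\,d\theta\,d\lambda,\qquad |f|\le|f_J|.$$
By Plancherel, $\|G\|_2^2\approx\iint|f|^2|\lambda|^{-k}\lessapprox h^k\|f_J\|_2^2$. The Fourier support of $G$ lies in a rectangle with sides $O(K)(1/h,\sigma/h,\dots,\sigma/h)$. Thus $|G|^2$ is dominated by its convolution with a normalized, rapidly decaying bump adapted to the dual rectangle. This gives
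$$\int|G|^2\,d(\Pi_J)_*\omega\lessapprox Mh^{-1}(\sigma/h)^k\|G\|_2^2 .\qquad\square$$

Let $\sigma_*$ be the largest dyadic number not exceeding $\sqrt{h/\ell}$. For a cube $L$, let $\varphi_L(z)$ be the product of those factors of $\varphi_{\ell,h}(z,\theta_L)$ whose angle is at least $\sigma_L$. If $J$ has side $\sigma_*$, then $\varphi_J=\varphi_{\ell,h}(\cdot,\theta)$ for all $\theta\in J$.

**Lemma 6.** *Let $Q\subset Q_0$ have diameter at most $\ell$, and let $I$ have side $\sigma\ge\sigma_*$. Let $J$ run over the cubes of side $\sigma_*$ in $I$. Then*
$$\int_Q\Big|\sum_J\varphi_Ju_J\Big|^2d\nu\lessapprox\sigma^\tau\ell^\kappa h^{a-\eta}\sum_J\|f_J\|_2^2 .$$
*If $I=\Omega$, the factor $h^{-\eta}$ can be replaced by $h^{-2\eta/3}$.*

*Proof.* **Step 1: masses.** For $L$ of side $\rho\ge\sigma_*$ put $\nu_L=\varphi_L\nu|_Q$. We claim that every box $B(z,\theta_L;\cdot)$ with parameters $K^{O(1)}(h/\rho^2,h/\rho,h)$ has $\nu_L$-measure $\lessapprox M(\rho)$, where
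$$M(\rho)=\begin{cases}h^{\alpha}\rho^{-an/k},&\rho\ge K^{-7},\\ h^{\alpha-\eta}\rho^{-an/k},&\rho<K^{-7}.\end{cases}$$

The first case follows from (2). In the second, let $\mathbf b'$ be the plank shape of angle $K^4\rho$ and thickness $h'=K^7h$. Its length is $\ell'=h/(K\rho^2)\le\ell$. Let $I'\supset L$ have side $K^4\rho$. Then $\varphi_L\le e_{\mathbf b',I'}\,\varphi_{\ell',h'}(\cdot,\theta_L)$. By (1), our box is covered by $K^{O(1)}$ of the rectangles in (6). Since $m(\mathbf b')\lessapprox M(\rho)$, the claim follows.

If $\sigma<K^7\sigma_*$, there are only $K^{O(1)}$ cubes $J$. The lemma then follows from Cauchy–Schwarz and Lemma 5 with $\omega=\nu_J$, because
$$h^{\alpha-1}\sigma_*^{k-an/k}\approx\sigma_*^\tau\ell^\kappa h^a.$$
So assume $\sigma\ge K^7\sigma_*$. Splitting the range of $\lambda$ into $O(K^5)$ intervals, we may also assume that
$$|\lambda-\lambda_0|\le K^{-2}|\lambda_0|$$
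on the supports of all the $f_J$, where $K^{-2}\le h|\lambda_0|\le K$. Put $\tilde h=K^3/|\lambda_0|\in[K^2h,K^5h]$.

For $L'\subset L$ let $\varphi_{L,L'}=\varphi_{L'}/\varphi_L\le1$, and define
$$U_L=\sum_{J\subset L}\varphi_{L,J}u_J .$$
If $L$ has side $\rho$, define coordinates $X=(X_1,X_2,X_3)\in\mathbb R\times\mathbb R^k\times\mathbb R$ by
$$\Psi_L(z)=\tilde h\,(X_1,\ \rho^{-1}X_2,\ \rho^{-2}X_3).$$
An *$L$-tile* $B$ is a unit grid cube in $X$, and $DB$ is its concentric dilate in $X$. Its volume in $z$ is $|B|\approx\tilde h^n\rho^{-n}$. By Step 1, $\nu_L(B)\lessapprox M(\rho)$.

**Step 2: decoupling on a tile.** Suppose $K^5\sigma_*\le\rho\le K^{-2}$. Let $L'$ run over the subcubes of $L$ of side $\rho/K$, so that $U_L=\sum_{L'}\varphi_{L,L'}U_{L'}$. Let $p=2n/k$. We claim that, for fixed $D\ge1$,
$$\sup_{2DB}\varphi_{L,L'}\lesssim_D\inf_{2DB}\varphi_{L,L'},\tag{7}$$
and that, up to negligible multiples of $\sum\|f_J\|_2^2$,
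$$\sup_B|U_L|^2\lessapprox|B|^{-2/p}\|U_L\|_{L^p(2B)}^2,\tag{8}$$
$$\|U_L\|_{L^p(DB)}^2\lesssim_DK^\varepsilon\sum_{L'}\|\varphi_{L,L'}U_{L'}\|_{L^p(2DB)}^2 .\tag{9}$$

In this step, "derivatives" means $X$-derivatives of positive order on $2DB$. Put $\tilde\ell=\tilde h/\rho^2\le K^{-2}$. The derivatives of $z$ of order $j$ are $O(\tilde\ell^j)$. For $\theta=\theta_L+\rho v\in3L$, Taylor expansion in $\theta$ gives
$$\tilde h^{-1}g(z,\theta)=X_1+v\cdot X_2+\tfrac12\tilde\ell^{-1}\,\nabla^2g(z,\theta_L)v\cdot v+\mathcal R_0,$$
where $\mathcal R_0$ has derivatives $O(\rho)$. Let $\mathsf M$ be the $X_3$-derivative of $\tilde\ell^{-1}\nabla^2g(z,\theta_L)$ at the centre of $B$. By (G1) and (G2), $\mathsf M$ is bounded and uniformly definite. Therefore
$$\tilde h^{-1}g(z,\theta)=(1,v,\tfrac12\mathsf Mv\cdot v)\cdot X+\mathcal R_1,$$
where $\mathcal R_1$ has derivatives $O(\rho+\tilde\ell)=O(K^{-2})$. In the same way, $\rho\tilde h^{-1}\nabla g(z,\theta)$ has derivatives $O(1)$.

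A factor of $\varphi_{L,J}$ has thickness $h'\gtrsim K\tilde h$ and angle less than $\rho$, and its cube lies in $L$. By the preceding bounds, its function $\zeta$ has derivatives $O(1/K)$. There are $O(\log^2(1/h))$ factors. Hence $\log\varphi_{L,J}$ and $\log\varphi_{L,L'}$ have derivatives $O(K^{-1}\log^3(1/h))=O(1)$. This proves (7).

Next, $\lambda\tilde h=\pm K^3+O(K)$ and $|\xi|\tilde h/\rho\lesssim K$. So the phase of $u_J$ equals
$$\pm K^3(1,v,\tfrac12\mathsf Mv\cdot v)\cdot X$$
plus a function with derivatives $O(K)$. Multiply $\varphi_{L,L'}U_{L'}$ by a smooth cutoff that equals $1$ on $DB$ and is supported in $2DB$. By nonstationary phase, the Fourier transform of the product in $X$ is negligible, and rapidly decaying, outside the $O(K)$-neighbourhood of
$$\{\pm K^3(1,v,\tfrac12\mathsf Mv\cdot v):\theta_L+\rho v\in3L'\}.$$
Bernstein's inequality gives (8). The decoupling theorem in $(X_2,X_3)$ for each fixed $X_1$, followed by Minkowski's inequality, gives (9).

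**Step 3: iteration.** Put
$$\mathcal A_D(L)=\sum_{L\text{-tiles }B}\nu_L(B)^{2/n}\|U_L\|_{L^p(DB)}^2 .$$
By (7) and $\varphi_{L,L'}\le1$,
$$\nu_L(B)^{2/n}\sup_{2DB}\varphi_{L,L'}^2\lesssim\nu_{L'}(B)^{2/n}\le\sum_{L'\text{-tiles }B'}\nu_{L'}(B\cap B')^{2/n}.$$
If $B$ meets $B'$, then (1) gives $2DB\subset D'B'$ with $D'=O(D)$. The sets $2DB$ have bounded overlap, and $2/n+2/p=1$. So (9) and Hölder's inequality in $B$ give
$$\mathcal A_D(L)\lesssim_DK^\varepsilon\sum_{L'}\mathcal A_{D'}(L').$$

Start at $\rho_0=K^{-2}\sigma$ and iterate until the side is $\rho_1\in[K^4\sigma_*,K^5\sigma_*)$. There are $O(1/\varepsilon)$ steps, so $D$ stays bounded and the total loss is $K^{O(1)}$.

At the start, Cauchy–Schwarz and (8) give
$$\int_Q\Big|\sum_J\varphi_Ju_J\Big|^2d\nu\lessapprox M(\rho_0)^{k/n}(\tilde h/\rho_0)^{-k}\sum_{\sigma_L=\rho_0}\mathcal A_2(L).$$

At the end, each $L$ contains $K^{O(1)}$ cubes $J$. For each $J$ and each $L$-tile $B$ meeting $Q$, choose a point of $\overline{DB}$ where $|u_J|$ is largest. These points lie within $O(\ell)$ of $Q$. By (1), their counting measure satisfies the hypothesis of Lemma 5 with $M=K^{O(1)}$. Hence
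$$\sum_{\sigma_L=\rho_1}\mathcal A_D(L)\lessapprox M(\rho_1)^{2/n}(\tilde h/\rho_1)^{k}\,h^{-1}\sigma_*^k\sum_J\|f_J\|_2^2 .$$

The constant in the lemma is therefore
$$\lessapprox h^{-1}\sigma^kM(\rho_0)^{k/n}M(\rho_1)^{2/n}\lessapprox h^{\alpha-1-\eta}\sigma^{k-a}\sigma_*^{-2\kappa}\approx\sigma^\tau\ell^\kappa h^{a-\eta}.$$
If $\sigma=1$, then $M(\rho_0)$ contains no factor $h^{-\eta}$, and only $h^{-2\eta/n}\le h^{-2\eta/3}$ appears. $\square$

The gain from $\eta$ to $2\eta/3$ drives the next section.

## 5. There are few bad cubes

For measures $\omega,\omega'$ on $Q_0$ put
$$N_\theta(\omega,\omega';w,h)=(\omega\times\omega')\{(z,z'):|\nabla P(\theta)|\le w,\ |P(\theta)|\le h\}.$$
For given $w$ and $h$, also put
$$\mathcal E_\theta(\omega)=hw^k\iint_{K^{-2}\le h|\lambda|\le K,\ |\xi|\le K/w}\big|\widehat{(\Pi_\theta)_*\omega}(\lambda,\xi)\big|^2\,d\lambda\,d\xi .$$

**Lemma 7.** *For small $h$, up to a negligible multiple of $\|\omega\|\|\omega'\|$,*
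$$N_\theta(\omega,\omega';C_0w,C_0h)\lesssim K^{-1}N_\theta(\omega,\omega';2C_0w,Kh)+\mathcal E_\theta(\omega)^{1/2}\mathcal E_\theta(\omega')^{1/2}.\tag{10}$$
*Moreover,*
$$\mathcal E_\theta(\omega)\lessapprox N_\theta(\omega,\omega;w,h).\tag{11}$$
*If $h\le\ell$, $w\ge\sqrt{\ell h}$ and $\operatorname{diam}Q\le\ell$, then*
$$\int_\Omega\mathcal E_\theta(\nu_\theta^{\ell,h}|_Q)\,d\theta\lessapprox\ell^\kappa h^{1+a-2\eta/3}\,\nu(Q).\tag{12}$$

*Proof.* Take a smooth $\chi(q_0,q)\ge0$ that equals $1$ for $|q_0|,|q|\le C_0$ and is supported in $|q_0|,|q|\le2C_0$. The left side of (10) is at most
$$\iint\chi(P(\theta)/h,\nabla P(\theta)/w)\,d\omega\,d\omega'.$$

Let $\chi^{\rm lo}$ be the convolution of $\chi$ in $q_0$ with $\phi_{K/2}$, where $\phi$ is a high order mollifier. Then $|\chi^{\rm lo}|\lesssim K^{-1}$, and $\chi^{\rm lo}$ is supported in $|q_0|\le K$, $|q|\le2C_0$. This gives the first term of (10).

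The Fourier transform of $\chi-\chi^{\rm lo}$ is bounded, and has negligible $L^1$ norm outside $\{K^{-2}\le|\lambda|\le K,\ |\xi|\le K\}$. Fourier inversion and Cauchy–Schwarz give the second term.

For (11), take a smooth $\chi_1$ supported in $\{|q_0|,|q|\le1\}$, with $\hat\chi_1\ge0$ everywhere and $\hat\chi_1\ge1$ on $\{|\lambda|,|\xi|\le1\}$. Majorize the indicator of the domain of integration by $\hat\chi_1(h\lambda/K,w\xi/K)$ and invert the Fourier transform.

For (12), fix $\xi$. Lemma 6 with $I=\Omega$ and duality give
$$\int_\Omega\int_{K^{-2}\le h|\lambda|\le K}\Big|\int_Qe^{-i(\lambda,\xi)\cdot\Pi_\theta(z)}\,d\nu^{\ell,h}_\theta(z)\Big|^2d\lambda\,d\theta\lessapprox\ell^\kappa h^{a-2\eta/3}\nu(Q).$$
Now integrate over $|\xi|\le K/w$. $\square$

Two dyadic cubes *touch* if their closures meet. For dyadic cubes $Q,Q'\subset Q_0$ of side $\ell$, write $Q\sim Q'$ if they do not touch but their parents do. Then $\ell\le|z-z'|\le4\ell$ on $Q\times Q'$. The following quantity counts tangent pairs at distance about $\ell$:
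$$\mathcal T(\ell,h)=\sum_{Q\sim Q'}\int_\Omega N_\theta\big(\nu_\theta^{\ell,h}|_Q,\ \nu_\theta^{\ell,h}|_{Q'};\sqrt{\ell h},h\big)\,d\theta .$$

**Lemma 8.** *For dyadic $h\le\ell\le1$ we have $\mathcal T(\ell,h)\lesssim\ell^\kappa h^{1+a-3\eta/4}$.*

*Proof.* By (2), $\mathcal T(\ell,h)\lesssim\ell^\alpha$. This suffices if $h>\ell/K^2$, or if $h$ exceeds a fixed small constant.

Otherwise put $w=\sqrt{\ell h}$ and $H=C_1Kh\le\ell$, where $C_1$ is a large fixed power of two. Apply (10). By (12), the second terms contribute $\lessapprox\ell^\kappa h^{1+a-2\eta/3}$ in total.

In the first terms, use (5) to replace the masks by $\varphi_{\ell,H}$. Partition $\Omega$ into cubes $I$ whose side is the largest dyadic number not exceeding $\sqrt{Kh/\ell}$. On each of them, $\varphi_{\ell,H}$ does not depend on $\theta$.

Suppose a pair in $Q\times Q'$ has $|P|\le Kh$ and $|\nabla P|\le2C_0w$ at some point of $I$. By (1), it has $|P|\le H$ and $|\nabla P|\le\sqrt{\ell H}$ on all of $I$. By (G2), the set where $|\nabla P|\le2C_0w$ has measure $\lesssim(w/\ell)^k\approx K^{-k/2}|I|$. Therefore
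$$\mathcal T(\ell,h)\le CK^{-1-k/2}\,\mathcal T(\ell,H)+C\ell^\kappa h^{1+a-3\eta/4}.$$
Since $a\le k/2$, we have $CK^{-1-k/2}(H/h)^{1+a-3\eta/4}\le\frac12$ for small $h$. The lemma follows by induction on decreasing $h$. $\square$

**Proposition 9.** *For small $\delta$,*
$$\int\sum_{I\in\mathcal Z(z)}\sigma_I^\tau\,d\nu(z)\lesssim\delta^{\eta/8}.$$

*Proof.* Fix a shape $\mathbf b=(\ell,w,h)$ with $h<\delta$, and let $\sigma=h/w$. For $I$ of side $\sigma$ and $\theta\in I$, put
$$Z_\theta=Z_I=\{z:I\in\mathcal Z(z),\ z\notin G_{\mathbf b,I}\},\qquad S=\int_\Omega\nu(Z_\theta)\,d\theta=\sigma^k\sum_I\nu(Z_I).$$
We will show that
$$S\lessapprox\sigma^ah^{\eta/4}.\tag{13}$$
This says that $\sum_I\sigma^\tau\nu(Z_I)\lessapprox h^{\eta/4}$. There are $O(\log(1/h))$ shapes of thickness $h$, so summing over dyadic $h<\delta$ proves the proposition.

If $\sigma>K^{-2}$, then $\ell\le w^2/h<K^4h$. By (2), each box has measure at most $A(K^4h)^\alpha\le m(\mathbf b)$, so $S=0$. Assume from now on that $\sigma\le K^{-2}$.

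**A comparison shape.** Put
$$\ell'=\min\Big\{\ell,\frac{(2C_0w)^2}{Kh}\Big\},\qquad w'=\min\{2C_0w,1\},\qquad\mathbf b'=(\ell',w',Kh).$$
If the second entry attains the minimum defining $\ell'$, then $w'=2C_0w\le\ell'$, and $\mathbf b'$ is a plank shape. Otherwise $w^2>\ell h$, so $\ell'=\ell=1$ and $w'^2\ge Kh$. In both cases $\mathbf b'$ is a shape, its angle exceeds $\sigma$, and
$$m(\mathbf b')\lesssim K^{1-\eta}m(\mathbf b).$$

Let $z\in Z_\theta$. By maximality, no cube strictly containing $I$ is bad for $z$. Hence
$$\varphi_{\ell,h}(z,\theta)=1,\qquad\nu_\theta^{\ell',Kh}\big(B(z,\theta;\ell',2C_0w,Kh)\big)\le m(\mathbf b').\tag{14}$$
The truncation of $w'$ at $1$ has no effect here, by (G1). On the other hand, (4) gives
$$\nu_\theta^{\ell,h}\big(B(z,\theta;\ell,C_0w,C_0h)\big)>m(\mathbf b).$$

Integrate this last inequality over $z\in Z_\theta$ and $\theta\in\Omega$. Call a pair $(z,z')$ *near* if the dyadic cubes of side $\ell'/2$ containing $z$ and $z'$ touch. Using (5), we obtain
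$$m(\mathbf b)S\le\mathcal N+\mathcal F.$$
Here $\mathcal F$ is the contribution of the pairs that are not near, and
$$\mathcal N=\sum_{Q,Q'}\int_\Omega N_\theta\big(\nu|_{Z_\theta\cap Q},\ \nu_\theta^{\ell',h}|_{Q'};C_0w,C_0h\big)\,d\theta,$$
summed over touching cubes of side $\ell'/2$.

**Near pairs.** Apply (10) to each term of $\mathcal N$. By (5) and (14), the first terms sum to
$$\lesssim K^{-1}m(\mathbf b')S\lesssim K^{-\eta}m(\mathbf b)S.$$
Since $\nu|_{Z_\theta}\le\nu_\theta^{\ell',h}$, (11) gives $\sum_Q\int\mathcal E_\theta(\nu|_{Z_\theta\cap Q})\,d\theta\lessapprox\mathcal N$. The other energies are bounded by (12). By Cauchy–Schwarz, the second terms therefore sum to
$$\lessapprox\big(\mathcal N\,\ell^\kappa h^{1+a-2\eta/3}\big)^{1/2}.$$
It follows that
$$\mathcal N\le CK^{-\eta}m(\mathbf b)S+CK^C\ell^\kappa h^{1+a-2\eta/3}.$$

**The remaining pairs.** There are none if $\ell'=1$, so we may assume $\ell'=(2C_0w)^2/(Kh)$. Each remaining pair lies in some $Q\times Q'$ with $Q\sim Q'$ of side $l\in[\ell'/2,\ell]$. For these $l$,
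$$C_0h\le K^2h\le l,\qquad C_0w\le\sqrt{lK^2h}.$$
By (5), the first part of (14), and Lemma 8,
$$\mathcal F\le\sum_l\mathcal T(l,K^2h)\lessapprox\ell^\kappa h^{1+a-3\eta/4}.$$

For small $\delta$ we have $CK^{-\eta}\le\frac12$. Thus $m(\mathbf b)S\lessapprox\ell^\kappa h^{1+a-3\eta/4}$, which is (13). $\square$

## 6. Proof of Theorem 1

Let $\mu$ be a compactly supported probability measure on $\Omega\times\mathbb R$ that gives mass $\lesssim r^s$ to every ball of radius $r$. Constants may now depend on $\mu$. Assume
$$\gamma:=a-(d-s)=s-1-\tau>0,$$
and take $\eta=\frac12\min\{\gamma,1\}$.

Let $\mathcal G$ be the set of $(z,\theta)$ such that $\theta$ lies in no cube of $\mathcal Z(z)$. Fix an even Schwartz function $\chi$ on $\mathbb R$ with $\hat\chi=1$ on $[-1,1]$ and $\hat\chi=0$ off $[-2,2]$. Put $\chi_h=h^{-1}\chi(\cdot/h)$ and
$$\mathcal I(h)=\iint 1_{\mathcal G}(z,\theta)\,\chi_h(g(z,\theta)-x_d)\,d\mu(\theta,x_d)\,d\nu(z).$$

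**Proposition 10.** *For dyadic $h\le1/4$ we have $|\mathcal I(h)-\mathcal I(2h)|\lesssim h^{\gamma/8}$, uniformly in small $\delta$.*

*Proof.* Put $\psi=\chi_h-\chi_{2h}$, $\varphi=\varphi_{1,h}$ and $\mu_I=\mu|_{I\times\mathbb R}$. Let
$$Y_I=\{z:I\in\mathcal Z(z)\},\qquad V_I(z)=\int\varphi(z,\theta)\,\psi(g(z,\theta)-x_d)\,d\mu_I .$$
Since $\varphi=1$ on $\mathcal G$, we have $1_{\mathcal G}=\varphi-\sum_{I\in\mathcal Z(z)}\varphi1_I$. Hence
$$\mathcal I(h)-\mathcal I(2h)=\int V_\Omega\,d\nu-\sum_I\int_{Y_I}V_I\,d\nu.\tag{15}$$

If $\sigma_I\le h$, the product of $I$ with an interval of length $h$ has $\mu$-measure $\lesssim h\sigma_I^{s-1}$. So $|V_I|\lesssim\sigma_I^{s-1}\le h^\gamma\sigma_I^\tau$. By Proposition 9, these cubes contribute $O(h^\gamma)$ to (15).

For $\sigma=\sigma_I>h$ we claim that
$$\int_{Y_I}|V_I|^2d\nu\lessapprox\sigma^\tau h^{\gamma-\eta}\|\mu_I\|,\qquad\int|V_\Omega|^2d\nu\lessapprox h^{\gamma-\eta}.\tag{16}$$

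Let $J$ have side at least $h$, and put $\tilde\mu_J=\mu_J*\phi_{h/K}$, where $\phi$ is a high order mollifier on $\mathbb R^d$. By Taylor's theorem, replacing $\mu_J$ by $\tilde\mu_J$ changes $\int\psi(g-x_d)\,d\mu_J$ by a negligible multiple of $\|\mu_J\|$. By Fourier inversion in $x_d$, the new integral is a wave $u_J$, with $\ell=1$ and $\xi=0$. It satisfies
$$\|f_J\|_2^2\lesssim\|\tilde\mu_J\|_1\|\tilde\mu_J\|_\infty\lessapprox h^{s-d}\|\mu_J\|.$$
For $\sigma\ge\sigma_*$, (16) now follows from Lemma 6.

For $h<\sigma<\sigma_*$, consider the shape $\mathbf b=(1,h/(2\sigma),h)$, whose angle is $2\sigma$. Every $z\in Y_I$ is good for $\mathbf b$ and the parent of $I$. So the measure $\omega=\varphi(\cdot,\theta_I)\,\nu|_{Y_I}$ satisfies the hypothesis of Lemma 5 on the cube $I$, with $M\lesssim h^{1-\eta}(h/\sigma)^a$. That lemma gives (16) in this case too.

By (16), Cauchy–Schwarz and Proposition 9, the remaining terms of (15) are
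$$\lessapprox h^{(\gamma-\eta)/2}\Big[1+\Big(\sum_I\sigma_I^\tau\nu(Y_I)\Big)^{1/2}\Big(\sum_{\sigma_I>h}\|\mu_I\|\Big)^{1/2}\Big]\lessapprox h^{\gamma/4}.\qquad\square$$

*Proof of Theorem 1.* For each closed interval, the set of $y$ for which $\Delta^y(E)$ contains that interval is closed in $\mathcal V$. So $\operatorname{Exc}(E)$ is Borel.

Suppose the theorem fails. Since $\dim E>\frac{d+1}2$, we can choose $s<\dim E$ and $a$ with
$$d-s<a\le k/2,\qquad \alpha=1+\tfrac d{d-1}a<\dim\operatorname{Exc}(E).$$
Frostman's lemma gives probability measures $\mu$ on $E$ and $\nu_F$ on a compact $F\subset\operatorname{Exc}(E)$, with exponents $s$ and $\alpha$ respectively.

Choose distinct points $x_*,y_*$ in their supports and pass to the normal form of Section 2. Restrict and renormalize both measures near these points, shrinking $F$ accordingly. We can then choose an interval $T$ such that $F\times T$ lies well inside $Q_0$ and $\Phi(\operatorname{supp}\mu\times F)$ lies in the middle half of $T$. Let $\nu_0=\nu_F\times dt/|T|$ on $F\times T$.

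**A family of level sets missing $E$.** Divide $T$ into intervals $T_j$ of length at most $\delta$. For each $j$ and each $y\in F$ there is $t\in T_j\setminus\Delta^y(E)$. Since $E$ is compact, the same $t$ works on a closed neighbourhood of $y$. Finitely many such neighbourhoods cover $F$, and they define a simple Borel function $t_j:F\to T_j$.

Let $\nu$ be the image of $\nu_0$ under the map $(y,t)\mapsto(y,t_j(y))$ for $t\in T_j$. By construction, $g(z,\theta)-x_d$ does not vanish on the compact set $\operatorname{supp}\nu\times\operatorname{supp}\mu$.

**The standing assumptions.** The $y$-marginal of $\nu$ is $\nu_F$, which gives (2). By (G1), the box in (3) is covered by $O(\ell/w)$ balls of radius $w$. Its projection to $y$ therefore has $\nu_F$-measure
$$\lesssim\ell w^{\alpha-1}\le w^a\ell^\kappa .$$
Since $|\partial_tg|\gtrsim1$, each of its $t$-fibres lies in an interval of length $O(h)$. We moved $t$ by at most $\delta\le h$, so (3) follows. In both cases $A$ is independent of $\delta$.

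**The contradiction.** Since $g-x_d$ is bounded away from zero on the supports, $\mathcal I(h)\to0$ as $h\to0$. Proposition 10 then gives $|\mathcal I(h)|\lesssim h^{\gamma/8}$, uniformly in $\delta$.

We have $\|\mu_I\|\lesssim\sigma_I^{s-1}\le\sigma_I^\tau$. So by Proposition 9, the pairs excluded by $\mathcal G$ have $\nu\times\mu$-measure $O(\delta^{\eta/8})$. Fix $h$ and let $\delta\to0$. Then $\nu\to\nu_0$ weakly, and we obtain
$$\Big|\iint\chi_h(g(z,\theta)-x_d)\,d\mu\,d\nu_0\Big|\lesssim h^{\gamma/8}.$$
But as $h\to0$,
$$\int_T\chi_h(g(y,t,\theta)-x_d)\,dt\longrightarrow|\partial_{x_d}\Phi(x,y)|\gtrsim1$$
uniformly on $\operatorname{supp}\mu\times F$. This is a contradiction. $\square$

*Proof of Corollary 2.* The hypothesis is equivalent to $\dim E>1+\frac d{d-1}(d-\dim E)$, and it implies $\dim E>\frac{d+1}2$. So $E\not\subset\operatorname{Exc}(E)$. On a manifold, first pass to a compact subset of a small convex ball whose dimension is still above the threshold. $\square$

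## 7. Proof of Theorem 3

An inversion turns spheres through a fixed point into hyperplanes. We then use the standard grid configuration of points and hyperplanes, shifted by half a step so that it has no incidences.

Call $(B,B',p)$ *admissible* if:

* $B,B'$ are closed balls with distinct rational centres $c,c'$ and positive rational radii at most $|c-c'|/100$;
* $p=c'+\rho e_d$, where $\rho$ is rational, $|\rho|\ge|c-c'|/2$, and $\rho(c_d-c_d')\le0$.

For fixed $B,B'$ and $y\in B'$, the numbers $|y-p|$ are dense in a half-line containing $\Delta^y(B)$.

Write $\bar x$ for the first $k$ coordinates of $x$. For an admissible triple, the maps
$$u(x)=\frac{2(x-p)}{|x-p|^2},\qquad v(y)=\frac{(\bar p-\bar y,\ 1)}{y_d-p_d}$$
are diffeomorphisms near $2B$ and $2B'$ respectively. Expanding the squares gives
$$|x-y|=|p-y|\iff u\cdot(y-p)=1\iff u_d=v_d+\bar u\cdot\bar v.\tag{17}$$

Let $s_1,s_2\in(1,d)$ satisfy $s_1+s_2=d+1$. For large $N$ put $N_i=N^{(s_i-1)/k}$, so that $N_1N_2=N$. Let
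$$\Lambda_1=N_1^{-1}\mathbb Z^k\times N^{-1}(\mathbb Z+\tfrac12),\qquad\Lambda_2=N_2^{-1}\mathbb Z^k\times N^{-1}\mathbb Z .$$
Suppose $u$ and $v$ lie within $c_1/N$ of $\Lambda_1$ and $\Lambda_2$ respectively. Then $u_d-v_d-\bar u\cdot\bar v$ is within $O(c_1/N)$ of $N^{-1}(\mathbb Z+\frac12)$. So (17) fails if $c_1$ is small enough, depending on the triple but not on $N$.

Let $b_i\ge0$ be a smooth periodic function of mean $1$, supported within $c_1/N$ of $\Lambda_i$, with $b_i\lesssim(N/N_i)^k=N^{d-s_i}$. Its integral over a ball of radius $r\le1$ is
$$\lesssim\begin{cases}N^{d-s_i}r^d,&r\le1/N,\\ N^{1-s_i}r,&1/N\le r\le1/N_i,\\ r^d,&r\ge1/N_i.\end{cases}$$
In each case this is $\lesssim r^{s_i}$, uniformly in $N$. Also $b_i\to1$ weakly as $N\to\infty$. Both properties pass to $b_1\circ u$ on $2B$ and to $b_2\circ v$ on $2B'$.

**Part (a).** Take $s_1=s_2=s=\frac{d+1}2$ and enumerate the admissible triples. Start with a smooth, compactly supported probability density $f_0$. For the $j$-th triple, take cutoffs $0\le\zeta,\zeta'\le1$ that equal $1$ near $B,B'$ and are supported in $2B,2B'$. Set
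$$f_j=f_{j-1}\big[1+\zeta\,(b_1\circ u-1)+\zeta'(b_2\circ v-1)\big]\ge0 .$$
Choose $N$ so large that $\int f_j\ge\int f_{j-1}-4^{-j}$ and, for every ball $D$ of radius $r\le1$,
$$\int_Df_j\le\int_Df_{j-1}+2^{-j}r^{s-1/j}.\tag{18}$$
This is possible. We have $\int_Df_j\le C_jr^s$ with $C_j$ independent of $N$, which gives (18) for all $r$ below some $r_j>0$. For $r\ge r_j$, weak convergence to a measure with bounded density is uniform over such balls.

By (18), $\int_Df_i\le\int_Df_j+r^{s-1/j}$ for all $i>j$. So a weak limit point of the $f_i$ is a nonzero measure with every Frostman exponent below $s$. It is supported on $E=\bigcap_j\operatorname{supp}f_j$. Hence $\dim E\ge s$.

Let $y\in E$. For every admissible triple with $y\in B'$, the construction gives $|y-p|\notin\Delta^y(E\cap B)$. So the compact set $\Delta^y(E\cap B)$ is nowhere dense. Countably many such balls $B$ cover $E\setminus\{y\}$. By Baire's theorem, $\Delta^y(E)$ has empty interior.

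**Part (b).** Take $s_1=s$ and $s_2=d+1-s$. Fix one pair $B,B'$ and enumerate the admissible points $p$. Start with one density supported in $B$ and another supported in $B'$. At step $j$ multiply them by $b_1\circ u$ and $b_2\circ v$ respectively, with a common large $N$. The same argument gives compact sets $E\subset B$ and $F\subset B'$ with $\dim E\ge s_1$, $\dim F\ge s_2$ and $F\subset\operatorname{Exc}(E)$. $\square$

## 8. Proof of Theorem 4

Take $s<\dim E$ and $0\le b'<b$, allowing $s=0$ if $\dim E=0$ and $b'=0$ if $b=0$. Choose probability measures $\mu$ on $E$ and $\nu_F$ on $F$, supported in small balls, such that $\mu$ has Frostman exponent $s$ and
$$\sup_y\int|y-y'|^{-b'}d\nu_F(y')<\infty.$$
Let $\chi$ be a cutoff to a small ball, equal to $1$ near $\operatorname{supp}\mu$. Let $\psi_R$ be a real, even Littlewood–Paley kernel on $\mathbb R$ at frequency $R\ge1$. Define
$$T_Rf(y,t)=\int\psi_R(t-\Phi(x,y))\chi(x)f(x)\,dx .$$

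For fixed $y$, use coordinates $x=x(\theta,\rho)$ with $\Phi(x,y)=\rho$. The kernel of $T_RT_R^*$ is
$$\mathcal K(y,t;y',t')=\int\psi_R(t-\rho)\,k_\rho(t')\,d\rho,\qquad k_\rho(t')=\int\psi_R\big(t'-\Phi(x(\theta,\rho),y')\big)\tilde\chi(\theta,\rho)\,d\theta,$$
where $\tilde\chi$ is smooth and compactly supported.

Write $y'=y+re$ with $|e|=1$. Then $\Phi(x(\theta,\rho),y')=\rho+r\Theta(\theta)$, where
$$\Theta=e\cdot\nabla_y\Phi(x(\theta,\rho),y)+O(r)\quad\text{in }C^\infty .$$
By the cinematic condition, the main terms form a compact family of functions with only nondegenerate critical points.

Since $r$ is small, stationary phase writes $\int e^{-i\lambda r\Theta}\tilde\chi\,d\theta$ as a sum of $O(1)$ terms $e^{-i\lambda c}a_0(\lambda r)$. Here $c$ is real, and $a_0$ is a symbol of order $-k/2$ with uniform bounds. Multiplying by $\hat\psi_R(\lambda)e^{-i\lambda\rho}$ and inverting the Fourier transform gives $\|k_\rho\|_1\lesssim(1+Rr)^{-k/2}$. Hence
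$$\iint|\mathcal K|\,dt'\,d\nu_F(y')\lesssim\int(R|y-y'|)^{-b'}d\nu_F(y')\lesssim R^{-b'}.$$
By Schur's test, $\|T_Rf\|^2_{L^2(\nu_F\times dt)}\lesssim R^{-b'}\|f\|_2^2$.

Apply this to $f=\mu*\phi_{R^{-1-\varepsilon}}$, where $\phi$ is a high order mollifier. Then $\|f\|_2^2\lesssim R^{(1+\varepsilon)(d-s)}$, and $T_Rf-T_R\mu$ is negligible. Let $\mu_y$ be the image of $\mu$ under $\Phi(\cdot,y)$, so that $T_R\mu(y,\cdot)=\psi_R*\mu_y$. Summing over dyadic $R$, with $\varepsilon$ small, shows that
$$\mu_y\in H^\varsigma(\mathbb R)\ \text{ for $\nu_F$-almost every }y,\qquad\text{whenever }2\varsigma<s+b'-d .$$

A nonzero measure in $H^\varsigma(\mathbb R)$ has support of dimension at least $1+2\varsigma$ if $\varsigma\le0$. It has an $L^2$ density if $\varsigma\ge0$, and a continuous density if $\varsigma>1/2$ [Mat, Chapter 5]. Taking $s$ and $b'$ close to $\dim E$ and $b$ gives (i)–(iii). $\square$

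## References

[BD] Bourgain, Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[BFOP] Borges, Foster, Ou, Palsson, *Nonempty interior of pinned distance and tree sets*, arXiv:2503.15709.

[BHS] Beltran, Hickman, Sogge, *Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds*, Anal. PDE 13 (2020).

[BIY] Burstein, Iosevich, Yavicoli, *Falconer's conjecture through descent and chaining*, arXiv:2611.14867.

[BOP] Borges, Ou, Pasquariello, preprint (2026); result as quoted in [GPPP, §1.1].

[BP] Boone, Palsson, *A pinned Mattila–Sjölin type theorem for product sets*, arXiv:2210.00675.

[CIW] Carbery, Iliopoulou, Wang, *Some sharp inequalities of Mizohata–Takeuchi-type*, Rev. Mat. Iberoam. 40 (2024).

[CPZ] Cohen, Pohoata, Zakharov, *Lower bounds for incidences*, Invent. Math. 240 (2025).

[DHL] Du, Harris, Li, *The divergence set for the wave equation in higher dimensions*, arXiv:2609.19691.

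[DORZ] Du, Ou, Ren, Zhang, *New improvement to Falconer distance set problem in higher dimensions*, arXiv:2309.04103.

[GIOW] Guth, Iosevich, Ou, Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).

[GPPP] Greenleaf, Palsson, Pham, Psaromiligkos, *Pinned configuration sets and slicing theorems via Fourier integral operators*, arXiv:2610.32088.

[GSW] Guth, Solomon, Wang, *Incidence estimates for well spaced tubes*, Geom. Funct. Anal. 29 (2019).

[IL] Iosevich, Liu, *Pinned distance problem, slicing measures and local smoothing estimates*, Trans. Amer. Math. Soc. 371 (2019); arXiv:1706.09851.

[ILX] Iosevich, Liu, Xi, *Microlocal decoupling inequalities and the distance problem on Riemannian manifolds*, arXiv:1909.05171.

[Liu] Liu, *An $L^2$-identity and pinned distance problem*, Geom. Funct. Anal. 29 (2019).

[Mat] Mattila, *Fourier Analysis and Hausdorff Dimension*, Cambridge University Press, 2015.

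[MO] Maldague, Ortiz, *Tangency counting for well-spaced circles*, preprint (2025).

[OAI] OpenAI, *The Falconer distance conjecture in all dimensions*, preprint (2026), github.com/openai/math.

[PS] Peres, Schlag, *Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions*, Duke Math. J. 102 (2000).
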